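\documentclass[reqno, 10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\lin}{\langle}
\newcommand{\rin}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\fault}{\mathrm{fault}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pf}{\noindent {\bf Proof:} }
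\newcommand{\epf}{\hfill $\Box$ \vspace{2mm}}
\begin{document}

\title[The Square-Root Iteration Bound for SDP]{Conditional Optimality of the \\ Square-Root Iteration Bound \\ for Semidefinite Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{{\bf Introduction}}

For more than thirty years, the best general bound on the number of iterations needed to solve a semidefinite program in $n \times n$ matrices has been about $\sqrt{n}$, the bound for interior-point methods \cite{Ren88,NN94}. Improvements are known under additional assumptions. Renegar \cite{Ren14} showed that for fixed relative accuracy, starting on the central path, a first-order method does better whenever the level sets have diameter $O(n^p)$ with $p < 1/2$. Song and Zhang \cite{SZ26}, extending Lee and Sidford \cite{LS19}, replace $n$ by the number of equations. Certain problems involving $M$-matrices need far fewer iterations \cite{Vla25,LST26}. It has remained open whether some method, of whatever order, improves on the exponent $1/2$ for all semidefinite programs.

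We show that no method does, unless every Boolean circuit admits a polynomial parallel speedup. We transform an arbitrary circuit with $T$ gates into a semidefinite program of order $T^{2+o(1)}$. The program has small integer data, the identity matrix is on its central path, and closing any fixed fraction of the initial optimality gap reveals the circuit's output. A method needing only $n^{1/2-c}$ rounds of linear algebra would thus evaluate every circuit in parallel time $T^{1-2c+o(1)}$.

The transformation is unconditional. The lower bound drawn from it is conditional, as must be expected, since an unconditional one would separate $\mathrm{P}$ from $\mathrm{NC}$. The bound applies to methods that see all of the data and perform any polynomial amount of parallelizable work in each iteration.

Earlier lower bounds are of three kinds. Some concern particular classes of interior-point methods, such as the $\Omega(n^{1/3})$ bound of Todd and Ye \cite{TY96} and the bounds for path following in \cite{NT02,DNT08,ABGJ18}. Others hide the problem behind an oracle \cite{Nem94,BJLLS19}. Neither kind limits a general algorithm that reads its input.

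The third kind comes from $\mathrm{P}$-completeness \cite{DLR79}. In the classical encoding of a circuit as a linear program, errors can double at every gate. The program is exponentially ill-conditioned, so its hardness does not rule out even a logarithmic number of iterations per halving of the gap. The closest earlier result we know is due to Goldwasser, Kalai and Rothblum \cite{GKR15}, whose logarithmic-space verifiers for $\mathrm{P}$ can be read as well-conditioned linear programs. Their size is an unspecified polynomial in $T$, which leads to a lower bound $n^{\delta}$ with unspecified $\delta > 0$. The idea of using reductions to determine the exact exponent of parallel time is Condon's \cite{Con94}.

Section~\ref{sect.thy} states the main theorem and derives the lower bound. Sections~\ref{sect.moment} through \ref{sect.center} prove the theorem. The proof relies on semidefiniteness, and the corresponding question for linear programming is left open.

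\section{{\bf Basic Theory}} \label{sect.thy}

Call a semidefinite program {\em centered} if it has the form
\[ \left. \begin{array}{rl}
\min & \tr(X) \\
\textrm{s.t.} & \mathcal{A}(X) = \mathcal{A}(I) \\
 & X \succeq 0 \end{array} \right\} \mathrm{SDP} \]
where $\mathcal{A}$ is a linear map on symmetric matrices of order $n$. The identity minimizes $\tr(X) - \ln\det X$, and so lies on the central path. Conversely, any program with a known point on the central path can be scaled to this form \cite[\S\S 4--5]{Ren14}.

Let $\gap := n - \mathrm{opt\_val}$, where $\mathrm{opt\_val}$ is the optimal value. As in \cite{Ren14}, the goal is a feasible matrix $Z$ satisfying
\begin{equation} \label{eqn.goal}
\tr(Z) - \mathrm{opt\_val} \, \leq \, \epsilon \cdot \gap \; .
\end{equation}
A short-step interior-point method attains the goal in $O(\sqrt{n} \, \log(n/\epsilon))$ iterations.

All circuits are Boolean, with fan-in at most two. The size of a circuit is its number of gates and inputs.

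\begin{thm} \label{thm.main}
Let $f$ be a circuit of size $T$ with one output, and let $\gamma$ be a power of two with $1/T \leq \gamma \leq 1/4$. In time $T^{O(1)}$ one can construct a circuit of depth $O(\log^2 T)$ that maps each input $u$ of $f$ to a centered program for which
\[ f(u) = 0 \ \Rightarrow \ \gap \leq \gamma \; , \qquad f(u) = 1 \ \Rightarrow \ \gap \geq 1/2 \; . \]
The order $n$ of the program is independent of $u$ and satisfies
\[ T \, \leq \, n \, \leq \, T^{2+o(1)}/\gamma \; . \]
There are at most $n^2$ equations, and their coefficients are integers with $O(\log T)$ bits.
\end{thm}

\begin{cor} \label{cor.speedup}
Fix $0 < \epsilon < 1$ and $0 < c < 1/2$. Assume there are circuits of size $n^{O(1)}$ and depth $O(n^{1/2-c})$ attaining (\ref{eqn.goal}) for all centered programs of order $n$ that have at most $n^2$ equations and integer coefficients of at most $\log^2 n$ bits. Then every circuit of size $T$ is equivalent to a circuit of size $T^{O(1)}$ and depth $T^{1-2c+o(1)}$. If the assumed circuits can be constructed in polynomial time, so can the equivalent circuit.
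\end{cor}
\pf Treat each output separately. Apply Theorem~\ref{thm.main} with a constant $\gamma < (1-\epsilon)/2$, and compute $Z$. Since $(1-\epsilon) \, \gap \leq n - \tr(Z) \leq \gap$, we have $f(u) = 1$ if and only if $n - \tr(Z) > \gamma$. \epf

Our hypothesis is that no such universal speedup exists.
\begin{quote}
{\bf Sequentiality Hypothesis:} There is no $c > 0$ for which every circuit of size $T$ is equivalent to a circuit of size $T^{O(1)}$ and depth $O(T^{1-c})$.
\end{quote}
The classical depth reduction of Paterson and Valiant \cite{PV76} achieves only $O(T/\log T)$. The hypothesis is a quantitative form of the worst-case non-parallelizability assumption of Bitansky et al.\ \cite{BGJPVW16}. Were it false, iterated hashing and the repeated squaring used in time-lock puzzles \cite{RSW96} would both admit polynomial parallel speedups.

Call an iterative method {\em shallow} if its initialization and each of its iterations are computed by circuits of size $n^{O(1)}$ and depth $n^{o(1)}$. An iteration can then form matrix products, solve linear systems \cite{Csa76}, and approximate eigenvalues and matrix exponentials, polynomially many at once. This covers the usual first-order and interior-point methods, run with polynomially many bits.

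\begin{cor} \label{cor.lower}
Assume the Sequentiality Hypothesis, and fix $0 < \epsilon < 1$ and $c > 0$. No shallow method attains (\ref{eqn.goal}) for all the programs of Corollary~\ref{cor.speedup} within $O(n^{1/2-c})$ iterations. This holds even for randomized methods that succeed with probability $2/3$.
\end{cor}
\pf We may assume $c < 1/2$. Composing the iterations gives circuits of depth $O(n^{1/2-c/2})$, to which Corollary~\ref{cor.speedup} applies. In the randomized case, take the majority of $O(T)$ independent evaluations of $f(u)$, and fix random bits that work for all inputs. \epf

Here is the reason for the exponent $2$ in Theorem~\ref{thm.main}. To keep errors from doubling, we track the single event that {\em all} of the values in use are right. Its indicator is approximated by a ``fingerprint,'' a polynomial $p$ that equals $1$ on the event and has magnitude at most $\eta$ elsewhere. When few values are in use, about $\eta^{-2}$ monomials suffice. A semidefinite matrix indexed by those monomials gives access to $p^2$, whose error is only $\eta^2$. This is the squaring familiar from quantum fingerprints \cite{BCWW01}. Thus we can take $\eta^2 \approx 1/T$, and spend about $T$ monomials on each of $T$ steps.

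A general circuit keeps many values in use, so we divide time hierarchically. An interval of $\ell$ steps will touch $O(\ell)$ values, tolerate $\eta^2 \approx \ell/T$, and cost about $\ell^2 \eta^{-2}$ monomials. There are $T/\ell$ such intervals, so every scale costs about $T^2$. The main work is in proving the properties of fingerprints without exceeding this budget of monomials.

\section{{\bf Moments of a Computation}} \label{sect.moment}

We first put the computation into a form in which few steps touch few cells, as in \cite{PF79}.

A {\em tape program} has four tapes, with cells numbered $0, 1, 2, \ldots$ and one bit per cell. Each tape has a head, initially on cell $0$. A step replaces the four scanned bits by a function of those bits, and then moves each head at most one cell. The functions and moves can vary from step to step, but are fixed in advance. Initially the input is at the start of the first tape and all other cells hold $0$. The output is the bit written on the first tape in the last step.

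\begin{lemma} \label{lem.tape}
A circuit of size $T$ can be converted in polynomial time into a tape program with $O(T \log^2 T)$ steps.
\end{lemma}
\pf Use the first tape as a stack. Any prescribed list of $O(\ell)$ of the top $O(\ell)$ bits, repetitions allowed, can be pushed in $O(\ell \log \ell)$ steps. Indeed, copy the bits with the required multiplicities, reorder them by merge sort on the other three tapes, and copy them back. The permutation is known, so all moves are fixed in advance.

Order the gates topologically. Suppose the at most $2\ell$ earlier values needed by $\ell$ consecutive gates are on top of the stack, and are to be replaced by the values of those gates. Push the values needed by the first half and recurse, do the same for the second half, and move the results down. The number of steps satisfies $t(\ell) \leq 2 \, t(\lceil \ell/2 \rceil) + O(\ell \log \ell)$. \epf

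Throughout the proof, $T$ is assumed to be large. Let
\[ \kappa := \lceil (\log_2 T)^{1/10} \rceil \; , \quad q := 2^{\kappa^2} \; , \quad h := q/2^{\kappa} \; , \quad b := h^{\kappa} \; . \]
Any quantity of the form $2^{o(\kappa^{10})}$ is $T^{o(1)}$. Add idle steps so that the program for $f$ has exactly $b^m \geq T$ steps, with $m$ as small as possible. Then $m = O(\kappa^7)$ and $b^m = T^{1+o(1)}$.

Introduce a Boolean variable for the initial content of each of the first $b^m$ cells of each tape, and one for each bit written in each step. A {\em polynomial} is a real function of these variables. Let $\viol_t$ be the indicator that the four variables written in step $t$ are not the prescribed function of the four variables read.

Fix an input $u$. A function of the variables is {\em right} at an assignment if it takes the value it has in the true computation on $u$, and is {\em wrong} otherwise. A {\em parity} is an $\F_2$-linear form $\alpha$ in the variables. Let $\delta_\alpha$ be the indicator that $\alpha$ is wrong, and let $\chi_\alpha := 1 - 2\delta_\alpha$. Then $\chi_\alpha \chi_\beta = \chi_{\alpha+\beta}$, and the characters $\chi_\alpha$ are a basis for the polynomials. The {\em support} of a polynomial is the set of parities in its expansion. Since $\chi_\alpha = \pm(-1)^\alpha$, the support does not depend on $u$.

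Let $\cM$ be a set of parities, to be specified in section~\ref{sect.count}. Let $L$ be a linear functional on polynomials satisfying
\begin{equation} \label{eqn.L}
L(1) = 1 \; , \qquad L(p^2) \geq 0 \ \textrm{ for all $p$ supported in $\cM$} \; .
\end{equation}
These are the constraints of a sparse moment relaxation \cite{Las01,FSP16}. Write $\lin p, p' \rin := L(pp')$ and $\|p\| := L(p^2)^{1/2}$. For a polynomial-valued function $w$ on a finite set, let $\bar{w} := \Ex_z w(z)$ and $\|w\|^2 := \Ex_z \|w(z)\|^2$, where $\Ex$ is the uniform average. We identify a polynomial with a constant function.

Positivity of $L$ is used only through three rules. Each is valid when the polynomials involved are supported in $\cM$.
\begin{itemize}
\item[(R1)] The form $\lin \; , \; \rin$ is a semi-inner product. In particular, a real matrix acts on polynomial-valued functions with norm at most its usual operator norm. Since $\|\chi_\alpha p\| = \|p\|$, multiplication by an average of signed characters, such as $\delta_\alpha$, does not increase norms.
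\item[(R2)] If $g \geq 0$ is a function of the parities in a subspace, then $L(gp^2) = \|\sqrt{g} \, p\|^2 \geq 0$. Here $\sqrt{g}$ is supported in that subspace.
\item[(R3)] $\|\delta_{\alpha_1 + \cdots + \alpha_l} \, p\| \leq \sum_i \|\delta_{\alpha_i} p\|$. This follows from $\delta_{\alpha+\beta} = \delta_\alpha + \chi_\alpha \delta_\beta$. It involves only the translates of the support of $p$ by the terms $\alpha_i$ and by the partial sums.
\end{itemize}
Each statement in sections~\ref{sect.finger} and \ref{sect.follow} carries the tacit hypothesis that the polynomials to which its proof applies the rules are supported in $\cM$. Section~\ref{sect.count} exhibits a small set $\cM$ for which the hypothesis holds wherever it is needed.

We encode the tapes by low-degree extensions \cite{BFLS91}. Let $\F$ be the field with $q$ elements, fix $H \subset \F$ with $|H| = h$, and let $\cX := \F^{\kappa m}$. The symbol $\Tr$ denotes the trace from a finite field to $\F_2$.

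A {\em segment} of level $j$ consists of cells $ib^j, \ldots, (i+1)b^j - 1$ of one tape. A {\em word} $P$ of level $j$ is the list of variables occupying such a segment at some time. Index the list by $H^{\kappa j}$, using base-$h$ digits with the least significant first. For $x \in \cX$, let $P(x)$ be the value, at the first $\kappa j$ coordinates of $x$, of the interpolant having degree less than $h$ in each coordinate. Thus $P(x)$ is an $\F$-linear combination of variables. Define
\[ \Par(P) := \{ \Tr(\tau P(x)) : \tau \in \F, \ x \in \cX \} \; , \]
a set of parities. For a set $W$ of words, $\Par(W)$ denotes the union.

Two identities are needed. A word of level $j \geq 1$ consists of $b$ subwords $P_e$ of level $j-1$, where $e \in H^\kappa$, and
\begin{equation} \label{eqn.sub}
P(x) = \sum_{e} \ell_e(x) \, P_e(x) \; ,
\end{equation}
where the $\ell_e$ are the Lagrange basis in coordinates $\kappa(j-1)+1, \ldots, \kappa j$. Setting those coordinates to $e$ shows $\Par(P_e) \subseteq \Par(P)$.

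Also, the total degree of $P(x)$ is less than $\kappa m h < q - 1$, so its sum over any line vanishes. Hence, for all $x^*, x \in \cX$,
\begin{equation} \label{eqn.line}
\Tr(\tau P(x^*)) = \sum_{\xi \in \F \setminus \{0\}} \Tr(\tau P(x_\xi)) \; , \quad \textrm{where } x_\xi := x^* + \xi(x - x^*) \; .
\end{equation}

\section{{\bf Fingerprints}} \label{sect.finger}

We use the following theorem of Alon, Goldreich, H\aa stad and Peralta \cite{AGHP92}. For all $N$ and $0 < \theta < 1$, one can construct in time $(N/\theta)^{O(1)}$ a multiset in $\F_2^N$, of size a power of two not exceeding $(2N/\theta)^2$, over which every nontrivial character has average at most $\theta$ in magnitude. Such a multiset is said to have bias $\theta$. Averaging over translations by its elements is a symmetric operator that preserves means and has norm at most $\theta$ on functions of mean zero.

Fix such a multiset $\Gamma$ in $\cX$ with bias $q^{-3}$. Since $\cX$ has dimension $O(\kappa^{10})$ over $\F_2$, we have $|\Gamma| \leq q^7$. Let $\Lambda = 2^r$ be the least power of two exceeding $8(b+1)|\Gamma|$, so that $r = \Theta(\kappa^3)$. Let $\K \supset \F$ be the field with $q^7$ elements, and let $\cY := \K^r \times \K$.

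In what follows, $W$ is a set of at most $8(b+1)$ words. For $x \in \cX$, list the forms $P(x+g)$, for $P \in W$ and $g \in \Gamma$, in an order fixed once and for all. Pad the list with zeros and index it by $\{0,1\}^r$. Let $G_{W,x}(\zeta)$, for $\zeta \in \K^r$, be its multilinear extension. For $y = (\zeta, \tau) \in \cY$, define
\[ \alpha_W(x,y) := \Tr(\tau \, G_{W,x}(\zeta)) \; , \qquad \varphi_W(x) := \Ex_y \, \chi_{\alpha_W(x,y)} \; . \]
We call the parities $\alpha_W(x,y)$ {\em labels}. Averaging over $\tau$ first shows that $\varphi_W(x)$ is the fraction of $\zeta$ for which $G_{W,x}(\zeta)$ is right. By transitivity of the trace, each label has an expansion
\begin{equation} \label{eqn.label}
\alpha_W(x,y) = \sum_{P \in W} \sum_{g \in \Gamma} \Tr(\tau_{P,g} \, P(x+g)) \quad \textrm{with } \tau_{P,g} \in \F \; .
\end{equation}

The first lemma is proved one coordinate at a time, as in the sum-check protocol \cite{LFKN92}.

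\begin{lemma} \label{lem.local}
If $\beta = \Tr(\tau P(x+g))$ with $\tau \in \F$, $P \in W$ and $g \in \Gamma$, then
\[ \|\delta_\beta \, \varphi_W(x) \, p\| \leq q^{-3} \|p\| \; . \]
\end{lemma}
\pf Let $\zeta^0 \in \{0,1\}^r$ be the index of $P(x+g)$. For $\zeta \in \K^r$, let $\zeta^i$ agree with $\zeta$ in the first $i$ coordinates and with $\zeta^0$ in the rest. Let $\pi_i$ be the indicator that $G_{W,x}(\zeta^i)$ is right.

If $\beta$ is wrong, then $\pi_0 = 0$. Moreover, a nonzero affine function of $\zeta_i$ has at most one root. Hence, at every assignment,
\[ \delta_\beta \pi_r \leq \sum_{i=1}^r (1 - \pi_{i-1})\pi_i \qquad \textrm{and} \qquad \Ex_{\zeta_i} (1 - \pi_{i-1})\pi_i \leq q^{-7} \; . \]
The first inequality involves only $r+1$ values of $G_{W,x}$. The second is determined by two values, since $G_{W,x}$ is affine in $\zeta_i$. By (R1) and (R2),
\[ \|\delta_\beta \, \varphi_W(x) \, p\|^2 \leq \Ex_\zeta \, L(\delta_\beta \pi_r p^2) \leq r q^{-7} \|p\|^2 \leq q^{-6} \|p\|^2 \; . \]
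\epf

\begin{lemma} \label{lem.global}
Let $\beta \in \Par(W)$, and let $v$ be a polynomial-valued function on $\cX$ satisfying $\delta_\beta v = v$. Then
\[ \| \Ex_x \, \varphi_W(x) v(x) \| \leq q^{-1} \|v\| \; . \]
\end{lemma}
\pf Write $\beta = \beta(x^*)$, where $\beta(x) := \Tr(\tau P(x))$ and $P \in W$. Let
\[ R(x) := \Ex_{g \in \Gamma} \, \varphi_W(x+g) \, v(x+g) \; . \]
The quantity to be bounded is $\|\bar{R}\|$. The bias of $\Gamma$ gives $\|R - \bar{R}\| \leq q^{-3}\|v\|$. Since $x = (x+g)+g$, Lemma~\ref{lem.local} gives $\Ex_x \|\delta_{\beta(x)} R(x)\| \leq q^{-3}\|v\|$.

By (\ref{eqn.line}) and (R3),
\begin{align*}
\|R(x)\| = \|\delta_\beta R(x)\| & \leq \sum_{\xi \neq 0} \|\delta_{\beta(x_\xi)} R(x)\| \\
 & \leq \sum_{\xi \neq 0} \Big( \|\delta_{\beta(x_\xi)} R(x_\xi)\| + \|R(x) - R(x_\xi)\| \Big) \; .
\end{align*}
Each $x_\xi$ is uniform when $x$ is. Averaging over $x$ thus gives $\|\bar{R}\| \leq 3q^{-2}\|v\| \leq q^{-1}\|v\|$. \epf

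Next we reduce the error by a random walk. A plain expander walk would spend about $\eta^{-4}$ monomials to reach error $\eta$, and we can afford only about $\eta^{-2}$. We borrow the remedy from Ta-Shma's wide replacement walk \cite{TS17}, in which consecutive steps read different coordinates of one long seed.

Let $\cZ := \cX \times \cY^\kappa$, with points $z = (x, y_1, \ldots, y_\kappa)$. Let $\lambda := 2^{-\kappa}$, so that $\lambda^\kappa = 1/q$. Fix a multiset $\Delta$ in $\cZ$ with bias $\lambda$ and size $O(\kappa^{20}) \, 4^\kappa$. On polynomial-valued functions on $\cZ$, define
\[ (Aw)(z) := \Ex_{t \in \Delta} \, w(z+t) \; , \qquad (F_i w)(z) := \chi_{\alpha_W(x,y_i)} \, w(z) \; , \]
\[ S_W := A F_\kappa A \cdots A F_1 A \; . \]
These operators commute with multiplication by a polynomial, and they do not increase norms. Given $w$, write $w_0 := Aw$ and $w_i := AF_i w_{i-1}$, so that $w_\kappa = S_W w$.

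\begin{lemma} \label{lem.walk}
If $\beta \in \Par(W)$ and $0 \leq i \leq \kappa$, then $\|\delta_\beta w_i\| \leq (3i+1)\lambda^i \, \|\delta_\beta w\|$.
\end{lemma}
\pf Replacing $w$ by $\delta_\beta w$, assume $\delta_\beta w = w$. Let $J$ be the operator that averages over $y_1, \ldots, y_\kappa$. Then $(1-J)A$ has norm at most $\lambda$. Define $v_0 := w_0$ and $v_l := AF_l(1-J)v_{l-1}$. By induction, $\|v_l\| \leq \lambda^l \|w\|$, $\|(1-J)v_l\| \leq \lambda^{l+1}\|w\|$, and
\[ w_i = v_i + \sum_{l=0}^{i-1} AF_i \cdots AF_{l+1} J v_l \; . \]

Consider the mean of the summand with index $l$, with the translation in each $A$ held fixed. The function $Jv_l$ depends only on $x$, and the operators $F_{l+1}, \ldots, F_i$ read different coordinates among $y_1, \ldots, y_\kappa$. Averaging over those coordinates and translating $x$ shows that the mean equals
\[ \Ex_x \, \varphi_W(x) \Big( (Jv_l)(x + t_{l+1}) \prod_{s=l+1}^{i-1} \varphi_W(x + t_s) \Big) \]
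for certain fixed $t_s \in \cX$. By Lemma~\ref{lem.global}, its norm is at most $q^{-1}\|v_l\|$.

Consequently $\|\bar{w}_i\| \leq (\lambda^i + 2/q)\|w\| \leq 3\lambda^i\|w\|$. The lemma follows by induction from $\|w_i\| \leq \|\bar{w}_i\| + \lambda\|w_{i-1}\|$. \epf

We measure progress by two seminorms,
\[ D_W(w) := |\Gamma| \sum_{P \in W} \, \max_{\beta \in \Par(P)} \|\delta_\beta w\| \; , \qquad \cE_W(w) := \|w - \bar{w}\| + D_W(w) \; . \]
Clearly $D_W(\bar{w}) \leq D_W(w)$ and $\cE_W(w) \leq \Lambda \|w\|$.

Regard $S_W$ as a matrix with polynomial entries. Its transpose is $S_W^{\top} = AF_1A \cdots AF_\kappa A$. Let $\rho := (7\lambda)^\kappa = 7^\kappa/q$.

\begin{prop} \label{prop.energy}
If $S$ is $S_W$ or $S_W^{\top}$, then
\begin{itemize}
\item[(a)] $\cE_W(Sw) \leq \rho \, \cE_W(w)$,
\item[(b)] $\|\overline{Sw} - \bar{w}\| \leq 4 \, \cE_W(w)$ and $\|Sw - w\| \leq 6 \, \cE_W(w)$,
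\item[(c)] $|\lin \overline{Sw} - \bar{w}, \, p \rin| \leq 4 \, \cE_W(w) \, D_W(p)$ for polynomials $p$.
\end{itemize}
\end{prop}
\pf The order of $F_1, \ldots, F_\kappa$ has played no role, so assume $S = S_W$. For every label $\alpha$, (\ref{eqn.label}) and (R3) give
\begin{equation} \label{eqn.lab}
\|\delta_\alpha p\| \leq D_W(p) \; .
\end{equation}
Splitting $w_{i-1}$ into its mean and the remainder, and applying (\ref{eqn.lab}) to the mean, we find
\begin{equation} \label{eqn.F}
\|(F_i - 1)w_{i-1}\| \leq 2 \, \cE_W(w_{i-1}) \; .
\end{equation}
Hence $\|w_i - \bar{w}_i\| \leq \lambda \|F_i w_{i-1} - \bar{w}_{i-1}\| \leq 3\lambda \, \cE_W(w_{i-1})$. With Lemma~\ref{lem.walk}, this gives
\[ \cE_W(w_i) \leq 3\lambda \, \cE_W(w_{i-1}) + (3i+1)\lambda^i \, \cE_W(w) \; . \]
Since $\cE_W(w_0) \leq \cE_W(w)$, induction shows $\cE_W(w_i) \leq (7\lambda)^i \, \cE_W(w)$, proving (a).

Because $A$ preserves means,
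\[ \overline{Sw} - \bar{w} = \sum_{i=1}^\kappa \overline{(F_i - 1)w_{i-1}} \; . \]
The first half of (b) follows from (\ref{eqn.F}) and $7\lambda \leq 1/2$. The second half follows upon adding $\|Sw - \overline{Sw}\| + \|w - \bar{w}\| \leq 2 \, \cE_W(w)$. For (c), use the same sum together with the identity $\lin (\chi_\alpha - 1)p', p \rin = \lin (\chi_\alpha - 1)p', \delta_\alpha p \rin$, the Cauchy--Schwarz inequality and (\ref{eqn.lab}). \epf

Let $\one$ be the constant function $1$. The {\em fingerprint} of $W$ of length $k$ is the polynomial
\[ p_{W,k} := \overline{S_W^k \one} \; . \]
It is an average of characters $\chi_\alpha$ that involve only variables of $W$. Proposition~\ref{prop.energy} gives $\cE_W(S_W^i \one) \leq \Lambda\rho^i$ and $\|p_{W,i+1} - p_{W,i}\| \leq 4\Lambda\rho^i$. Since $\rho \leq 1/2$, it follows that
\begin{equation} \label{eqn.conv}
D_W(p_{W,k}) \leq \Lambda\rho^k \; , \qquad \|S_W^i \one - p_{W,k}\| \leq 9\Lambda\rho^i \quad \textrm{for } i \leq k \; .
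\end{equation}

\section{{\bf Following the Computation}} \label{sect.follow}

We must now compare fingerprints of different sets. Multiplying them is not an option, because that would square the number of monomials. Instead we turn one into the other gradually, adding a step at one end of the walk and deleting a step at the other.

\begin{prop} \label{prop.hybrid}
Let $V$ and $W$ be sets of at most $8(b+1)$ words, with $\Par(V) \subseteq \Par(W)$. Let $1 \leq k \leq \Lambda$ and $\eta := \Lambda^5\rho^k$. Then
\begin{itemize}
\item[(a)] $\|\delta_\beta \, p_{W,k}\| \leq \|\delta_\beta \, p_{V,k'}\| + \eta$ for parities $\beta$ and integers $k' \geq k$,
\item[(b)] $|\lin p_{W,k} - p_{V,k}, \, p \rin| \leq \big( 8 D_W(p_{V,k}) + \eta \big) \, D_W(p)$ for polynomials $p$.
\end{itemize}
\end{prop}
\pf The hypothesis implies $D_V \leq \Lambda D_W$ and $\cE_V \leq \Lambda\cE_W$. Let $\psi_i := S_W^i S_V^{k-i}\one$, and for $0 \leq i < k$ let
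\[ d_i := S_W\psi_i - \psi_{i+1} = S_W^{i+1}(S_V - 1)S_V^{k-i-1}\one \; . \]
By transposition, $\bar{d}_i$ is the mean of $(S_V^{\top} - 1)\tilde{\psi}_i$, where $\tilde{\psi}_i := (S_V^{\top})^{k-i-1}(S_W^{\top})^{i+1}\one$. Proposition~\ref{prop.energy}(a) gives
\[ \cE_V(\tilde{\psi}_i) \leq \rho^{k-i-1}\Lambda \, \cE_W\big((S_W^{\top})^{i+1}\one\big) \leq \Lambda^2\rho^k \; . \]
Parts (b) and (c) of that proposition then give
\begin{equation} \label{eqn.d}
\|\bar{d}_i\| \leq 4\Lambda^2\rho^k \; , \qquad |\lin \bar{d}_i, p \rin| \leq 4\Lambda^3\rho^k D_W(p) \; .
\end{equation}
Also,
\[ \|d_i - \bar{d}_i\| \leq \cE_W(d_i) \leq \rho^{i+1}\Lambda \, \|(S_V - 1)S_V^{k-i-1}\one\| \leq 6\Lambda^2\rho^k \; . \]
Thus $\|d_i\| \leq 10\Lambda^2\rho^k$, and so $\|\delta_\beta\psi_{i+1}\| \leq \|\delta_\beta\psi_i\| + 10\Lambda^2\rho^k$. Summing over $i$ and using (\ref{eqn.conv}),
\[ \|\delta_\beta \, p_{W,k}\| \leq \|\delta_\beta\psi_k\| \leq \|\delta_\beta \, p_{V,k'}\| + (9\Lambda + 10k\Lambda^2)\rho^k \; , \]
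which proves (a).

For (b), write
\[ p_{W,k} - p_{V,k} = \sum_{i=0}^{k-1} \big( \overline{S_W\psi_i} - \bar{\psi}_i - \bar{d}_i \big) \; . \]
By (\ref{eqn.conv}),
\[ \cE_W(\psi_i) \leq \rho^i \, \cE_W(S_V^{k-i}\one) \leq \rho^i D_W(p_{V,k}) + 9\Lambda^2\rho^k \; . \]
Proposition~\ref{prop.energy}(c) and (\ref{eqn.d}) now bound the left side of (b) by
\[ \big( 8D_W(p_{V,k}) + k(36\Lambda^2 + 4\Lambda^3)\rho^k \big) \, D_W(p) \; . \]
\epf

Divide the $b^m$ steps into consecutive intervals of $b^j$ steps, called {\em epochs} of level $j$. The {\em window} of an epoch $B$ of level $j$ is the set of level-$j$ segments containing a cell scanned during $B$. It has at most two segments on each tape. Let $\In(B)$ and $\Out(B)$ be the sets of words occupying the window just before and just after $B$.

Let $Q := q^{15}$ and $\sigma := \gamma/(2Q^m)$. Note that $Q^m = 2^{O(\kappa^9)}$. For $0 \leq j \leq m$, let $k_j$ be the least integer for which $\eta_j := \Lambda^5\rho^{k_j}$ satisfies
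\begin{equation} \label{eqn.eta}
\eta_j^2 \leq \sigma \, b^{\,j-m-1}/(m+1) \; .
\end{equation}
Then $1 \leq k_m \leq \cdots \leq k_0 = O(\kappa^8)$. For an epoch $B$ of level $j$, define
\[ \fault(B) := \max_{\beta \in \Par(\Out(B))} \|\delta_\beta \, p_{\In(B),k_j}\| \; . \]
If $L$ were a true expectation, $\fault(B)^2$ would approximate the largest probability that the epoch begins with right values and ends with a given parity wrong.

The next proposition shows that the squares of faults add, rather than compound. The phenomenon is the one behind the quantum union bound \cite{Gao15}.

\begin{prop} \label{prop.fault}
If $B$ is the single step $t$, then $\fault(B)^2 \leq L(\viol_t) + \eta_0^2$. If $B$ has level $j \geq 1$ and consists of the epochs $B_1, \ldots, B_b$, then
\[ \fault(B)^2 \leq Q \sum_{i=1}^b \big( \fault(B_i)^2 + \eta_j^2 \big) \; . \]
\end{prop}
\pf At level $0$, a word is a single variable, which is also its only nonzero parity. Let $p := p_{\In(B),k_0}$. If $\beta$ is a variable written in step $t$, then $\delta_\beta \leq \viol_t + \sum_\alpha \delta_\alpha$, where $\alpha$ ranges over the variables read. By (R2),
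\[ \|\delta_\beta p\|^2 \leq \|p \, \viol_t\|^2 + \sum_\alpha \|\delta_\alpha p\|^2 \; . \]
The first term is at most $\|\viol_t\|^2 = L(\viol_t)$, because $p$ is an average of characters. The sum is at most $\eta_0^2$, by (\ref{eqn.conv}).

Now let $j \geq 1$ and $\eta := \eta_j$. Let $W_0 := \In(B)$. Obtain $W_i$ from $W_{i-1}$ by adding the words occupying the window of $B$ just after $B_i$. Let $p_i := p_{W_i,k_j}$, so that $D_{W_i}(p_i) \leq \eta$.

The words in $\In(B_i)$ are subwords of words in $W_{i-1}$. Hence, by Proposition~\ref{prop.hybrid}(a),
\[ \|\delta_\beta \, p_{i-1}\| \leq \fault(B_i) + \eta \quad \textrm{for all } \beta \in \Par(\Out(B_i)) \; . \]
Each of the at most eight new words in $W_i$ differs from a word in $W_{i-1}$ in at most two subwords, and its changed subwords belong to $\Out(B_i)$. By (\ref{eqn.sub}), each of its parities is a sum of at most three elements of $\Par(W_{i-1})$ and at most two of $\Par(\Out(B_i))$. Thus, by (R3),
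\[ D_{W_i}(p_{i-1}) \leq \eta + 8|\Gamma| \big( 2 \, \fault(B_i) + 5\eta \big) \leq e_i := 41|\Gamma| \big( \fault(B_i) + \eta \big) \; . \]
Since $W_i \subseteq W_b$, we also have $D_{W_i}(p_b) \leq \eta$. Proposition~\ref{prop.hybrid}(b) now gives
\begin{align*}
\|p_{i-1} - p_b\|^2 - \|p_i - p_b\|^2 & = \lin p_{i-1} - p_i, \; p_{i-1} + p_i - 2p_b \rin \\
 & \leq (8e_i + \eta)(e_i + 3\eta) \, \leq \, 36 e_i^2 \; .
\end{align*}
Summing, $\|p_0 - p_b\|^2 \leq 36\sum_i e_i^2$. Finally, $\Out(B) \subseteq W_b$ implies $\fault(B) \leq \|p_0 - p_b\| + \eta$. The proposition follows because $|\Gamma|^2 \leq q^{14}$ and $q$ is large. \epf

Let $B^*$ be the epoch of level $m$. Let $p_u := p_{\In(B^*),k_m}$, the fingerprint of the initial configuration on input $u$. Let $o$ be the output variable, regarded as a $0/1$-valued polynomial. Define
\[ \viol(L) := \sum_t L(\viol_t) \; , \qquad \val_u(L) := \|o \, p_u\|^2 = L(o \, p_u^2) \; . \]
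Both are linear in $L$, and $0 \leq \val_u(L) \leq 1$ by (R1).

\begin{cor} \label{cor.sound}
If $f(u) = 0$ and $\viol(L) \leq \sigma$, then $\val_u(L) \leq \gamma$. If $f(u) = 1$ and $L$ is evaluation at the true computation on $u$, then $\viol(L) = 0$ and $\val_u(L) = 1$.
\end{cor}
\pf If $f(u) = 0$, then $o$ is the indicator that the output variable is wrong. That variable lies in $\Par(\Out(B^*))$. By Proposition~\ref{prop.fault} and (\ref{eqn.eta}),
\[ \val_u(L) \leq \fault(B^*)^2 \leq Q^m \Big( \viol(L) + \sum_{j=0}^m b^{\,m-j+1}\eta_j^2 \Big) \leq 2Q^m\sigma = \gamma \; . \]
For the second claim, note that every $\chi_\alpha$ equals $1$ at the true computation. \epf

\section{{\bf Counting the Parities}} \label{sect.count}

We now specify $\cM$ and discharge the tacit hypothesis. Fix an epoch $B$ of level $j$.

If $j \geq 1$, the {\em sets of $B$} are $W_0, \ldots, W_b$ and $\In(B_1), \ldots, \In(B_b)$, and the {\em words of $B$} are the words in $W_b$ together with their subwords of level $j-1$. If $j = 0$, the only set of $B$ is $\In(B)$, and the words of $B$ are those in $\In(B) \cup \Out(B)$.

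A {\em walk of $B$} is a function $S^i \hat{S}^{l}\one$ with $i + l \leq k_j + 1$, where each of $S$ and $\hat{S}$ has the form $S_W$ or $S_W^{\top}$ for some set $W$ of $B$. Let $\Omega(x)$ consist of all parities that occur, before any cancellation, in the value of a walk of $B$ at some point $(x, y_1, \ldots, y_\kappa)$.

We need three more terms.
\begin{itemize}
\item A point is {\em near} $x$ if it differs from $x$ by a sum of at most $2\kappa$ elements, each belonging to $\Gamma$ or to the projection of $\Delta$ onto $\cX$.
\item The parities {\em local at $x$} are the parities $\Tr(\tau P(x+g))$, for words $P$ of $B$ and $g \in \Gamma \cup \{0\}$, together with the labels $\alpha_W(x,y)$ for sets $W$ of $B$ and the partial sums of their expansions (\ref{eqn.label}).
\item The {\em line parities} for $(x^*,x)$ are the terms and partial sums in (\ref{eqn.line}), for words $P$ of $B$ and $\tau \in \F$.
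\end{itemize}
Let $\cM_B(x^*,x)$ consist of all sums of one element of $\Omega(x')$ for some $x'$ near $x$, at most $2r$ parities each local at $x^*$ or at a point near $x$, and at most one line parity for $(x^*,x)$. Let $\cM$ be the union of these sets over all $B$, $x^*$ and $x$. It does not depend on $u$.

\begin{prop} \label{prop.count}
For this set $\cM$, the bounds $0 \leq \val_u(L) \leq 1$ and Corollary~\ref{cor.sound} hold for all $u$ and all $L$ satisfying (\ref{eqn.L}). Moreover, $T \leq |\cM| \leq T^{2+o(1)}/\gamma$, and $\cM$ can be listed in time $T^{O(1)}$.
\end{prop}
\pf We review the uses of (R1)--(R3). Taking sums and means only forms unions of supports, so it suffices to examine the multiplications.

Section~\ref{sect.follow} applies Proposition~\ref{prop.energy}, directly or through (\ref{eqn.conv}), only in the following situation. For some epoch $B$, the set $W$ is a set of $B$, the function $w$ is a walk of $B$ or a difference of two, and $p$ is a combination of means of walks of $B$. (For the estimate involving $p_{V,k'}$, the epoch is $B_i$.) The remaining steps of that section multiply values of walks by characters of sums of at most five parities local at a single point $x^*$. At level $0$ they multiply by functions of eight variables, which are local at every point. All of these products are supported in $\cM$.

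Consider next the proofs of Proposition~\ref{prop.energy} and Lemma~\ref{lem.walk} for such $w$. They form functions from $w$ by means of $A$, $J$ and the $F_i$. The value of such a function at $(x, y_1, \ldots, y_\kappa)$ is supported on sums of an element of $\Omega(x')$ and at most $\kappa$ labels, where $x'$ and the points of the labels are near $x$. These values are multiplied by characters local at just one further point $x^*$. In Lemma~\ref{lem.walk} and in the definition of $D_W$, the character is $\chi_\beta$. In (\ref{eqn.lab}), (\ref{eqn.F}) and part (c), it comes from a label, or from a term or partial sum of a label. The two kinds never occur together, because the proof of Lemma~\ref{lem.walk} uses neither (\ref{eqn.lab}) nor (\ref{eqn.F}).

Lemma~\ref{lem.global} is applied only within Lemma~\ref{lem.walk}, with the same $\beta = \beta(x^*)$. There $R(x)$ has support of the form just described. The proof multiplies $R(x)$ by the character of $\beta(x)$ or of one line parity for $(x^*,x)$. It also invokes Lemma~\ref{lem.local}, which adds at most $r+1$ labels at a point near $x$. Since $\kappa + r + 8 \leq 2r$, every support lies in $\cM$. This proves the first claim.

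For the count, we have $|\cY| = 2^{O(\kappa^5)}$. There are $2^{O(\kappa^3)}$ points near $x$, $2^{O(\kappa^5)}$ parities local at a point, $2^{O(\kappa^3)}$ line parities for a pair, and $2^{O(\kappa^3)}$ walks of $B$. Each value of a walk is an average of at most $|\Delta|^{(\kappa+1)(k_j+1)}$ characters. Hence
\[ |\cM_B(x^*,x)| \leq 2^{O(\kappa^8)} \, |\Delta|^{(\kappa+1)k_j} \; . \]
Now $|\Delta|^{\kappa+1} \leq \rho^{-2} \, 2^{O(\kappa\log\kappa)}$ and $k_j = O(\kappa^8)$. Minimality of $k_j$ in (\ref{eqn.eta}) gives $\rho^{-2k_j} \leq T^{o(1)} b^{m-j}/\gamma$. Therefore
\[ |\cM_B(x^*,x)| \leq T^{o(1)} \, b^{m-j}/\gamma \; . \]

The set $\cM_B(x^*,x)$ depends only on the first $\kappa j$ coordinates of $x^*$ and $x$. For each of the two points there are $q^{\kappa j} = b^j \, 2^{O(\kappa^9)}$ possibilities. As there are $b^{m-j}$ epochs of level $j$,
\[ |\cM| \leq \sum_{j=0}^m b^{m-j} \cdot b^{2j} \cdot T^{o(1)} \, b^{m-j}/\gamma = T^{2+o(1)}/\gamma \; . \]
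The same enumeration lists $\cM$ in polynomial time. Finally, $\cM$ contains every variable written, so $|\cM| \geq T$. \epf

\section{{\bf Placing the Identity on the Central Path}} \label{sect.center}

The constraints on $L$ do not depend on the input $u$. We can therefore compute their analytic center in advance, and scale it to the identity.

\noindent {\bf Proof of Theorem~\ref{thm.main}:} Associate with $L$ the matrix $M$, indexed by $\cM$, with entries $M_{\alpha\beta} := L((-1)^{\alpha+\beta})$. The matrices arising from (\ref{eqn.L}) are exactly the positive semidefinite matrices with unit diagonal whose entries depend only on $\alpha+\beta$. Both $\viol$ and $\val_u$ are linear functions of $M$.

Let $\cK$ be the set of positive semidefinite block-diagonal matrices
\[ U = \mathrm{diag}\big( M, \ \sigma - \viol(M) \big) \]
with $M$ of this form. Their order is $\nu := |\cM| + 1$. Write $\val_u(U) := \val_u(M)$.

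Let $M_0$ be the matrix of the true computation on the all-zero input, and let $\theta := \sigma/(2b^m)$. The choice $M = (1-\theta)M_0 + \theta I$ gives a point of $\cK$ with $U \succeq \theta I$. The maximizer $E^*$ of $\ln\det$ on $\cK$ satisfies $\tr((E^*)^{-1}U) = \nu$ for all $U \in \cK$, and hence $E^* \succeq (\theta/\nu)I$.

Within its affine hull, $\cK$ contains a known ball of radius $\theta \geq T^{-O(1)}$. All entries of its points are at most $1$ in magnitude, so $-\ln\det$ is $\nu^{-2}$-strongly convex on it. The ellipsoid method \cite{GLS88} thus approximates $E^*$ to any inverse-polynomial precision in polynomial time. Round the moments of the approximation to obtain $E$, and round a square root of $(1-\gamma/2)E$ to obtain $G$. With $O(\log T)$ binary digits, we can arrange that $E \in \cK$ and
\[ (1-\gamma)E \preceq GG^{\top} \preceq E \; , \qquad \tr(E^{-1}U) \leq \tfrac{3}{2}\nu \ \textrm{ for all } U \in \cK \; . \]

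For symmetric $Y$ of order $\nu$, let $U(Y) := E + G(Y - I)G^{\top}$. Consider the matrices
\[ X = \mathrm{diag}\Big( Y, \ \ \big(2 - \tr(Y)/\nu\big) I_\nu \, , \ \ 1 + \val_u(E) - \val_u(U(Y)) \Big) \]
for which $U(Y)$ lies in the affine hull of $\cK$. They have order $n := 2\nu+1$, and they form an affine space containing $I$. This space defines a centered program, with objective
\begin{equation} \label{eqn.obj}
\tr(X) = n + \val_u(E) - \val_u(U(Y)) \; .
\end{equation}

If $X$ is feasible, then $U(Y) \succeq GYG^{\top} \succeq 0$, so $U(Y) \in \cK$. When $f(u) = 0$, Corollary~\ref{cor.sound} and (\ref{eqn.obj}) give $\gap \leq \gamma$.

When $f(u) = 1$, choose $U^* \in \cK$ with $\val_u(U^*) = 1$, and define $Y$ by $U(Y) = (1-\gamma)U^* + \gamma E$. Then
\[ 0 \preceq GYG^{\top} = (1-\gamma)U^* + GG^{\top} - (1-\gamma)E \preceq (1-\gamma)U^* + \gamma E \; . \]
Since $(GG^{\top})^{-1} \preceq E^{-1}/(1-\gamma)$, it follows that $\tr(Y) \leq \frac{3}{2}\nu + \frac{\gamma}{1-\gamma}\nu \leq 2\nu$. The last entry of $X$ is nonnegative because $0 \leq \val_u \leq 1$ on $\cK$. Thus $X$ is feasible, and
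\[ \gap \geq 1 - \gamma - \val_u(E) \; . \]
This is at least $1/2$ if $\val_u(E) \leq \gamma$. If instead $\val_u(E) > \gamma$, then $f(u) = 1$ by Corollary~\ref{cor.sound}. In that case we output the centered program with $\mathcal{A} = 0$, for which $\gap = n$.

It remains to compute the data from $u$. The affine space is described by at most $n^2$ equations, and only the equation for the last entry of $X$ depends on $u$. The polynomial $p_u$ is a fixed average of $T^{O(1)}$ characters, the number being a power of two. Each character is $\pm(-1)^\alpha$, where $\alpha$ involves only initial variables, so the sign is a parity of $u$. Hence the coefficients of $\val_u$, of the equation, and the number $\val_u(E)$ are dyadic numbers with $O(\log T)$ bits, computable from $u$ in polynomial size and depth $O(\log^2 T)$. Clearing denominators and invoking Proposition~\ref{prop.count} completes the proof. \epf

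\section{{\bf Closing Remarks}}

Under the Sequentiality Hypothesis, the advantage that first-order methods enjoy in \cite{Ren14} on programs with small level sets cannot be extended to all programs. Nor can it be obtained by a shallow reformulation, since the reformulation could serve as the initialization in Corollary~\ref{cor.lower}. The same lower bound holds for hyperbolic programs of degree $n$, which include semidefinite programs of order $n$.

The parameter $\gamma$ in Theorem~\ref{thm.main} also limits partial progress. Closing merely a fraction $4\gamma$ of the gap, on the programs of order $n$ that we construct, evaluates circuits of size at least $(\gamma n)^{1/2-o(1)}$. Moreover, no feasible matrix need be produced. An estimate of $\gap$ to within any constant factor is enough for Corollary~\ref{cor.speedup}.

Our results concern iterations and parallel time, not total arithmetic. They determine the exponent of $n$ for fixed $\epsilon$, but say nothing about the factor $\log(1/\epsilon)$ in the interior-point bound.

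The main question left is linear programming. Semidefiniteness allowed us to pay only $\eta^2$ for a fingerprint with error $\eta$. Without it, the same plan would seem to call for $\eta \approx 1/T$, and hence for at least $T^3$ inequalities. We have proved no bound for linear programs, and it may be that their optimal exponent is smaller than $1/2$.

\begin{thebibliography}{99}

\bibitem{ABGJ18} X. Allamigeon, P. Benchimol, S. Gaubert and M. Joswig. Log-barrier interior point methods are not strongly polynomial. {\em SIAM J. Appl. Algebra Geom.} 2, 2018.

\bibitem{AGHP92} N. Alon, O. Goldreich, J. H\aa stad and R. Peralta. Simple constructions of almost $k$-wise independent random variables. {\em Random Structures Algorithms} 3, 1992.

\bibitem{BFLS91} L. Babai, L. Fortnow, L. Levin and M. Szegedy. Checking computations in polylogarithmic time. {\em STOC}, 1991.

\bibitem{BGJPVW16} N. Bitansky, S. Goldwasser, A. Jain, O. Paneth, V. Vaikuntanathan and B. Waters. Time-lock puzzles from randomized encodings. {\em ITCS}, 2016.

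\bibitem{BJLLS19} S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li and A. Sidford. Complexity of highly parallel non-smooth convex optimization. {\em NeurIPS}, 2019.

\bibitem{BCWW01} H. Buhrman, R. Cleve, J. Watrous and R. de Wolf. Quantum fingerprinting. {\em Phys. Rev. Lett.} 87, 2001.

\bibitem{Con94} A. Condon. A theory of strict P-completeness. {\em Comput. Complexity} 4, 1994.

\bibitem{Csa76} L. Csanky. Fast parallel matrix inversion algorithms. {\em SIAM J. Comput.} 5, 1976.

\bibitem{DNT08} A. Deza, E. Nematollahi and T. Terlaky. How good are interior point methods? Klee--Minty cubes tighten iteration-complexity bounds. {\em Math. Program.} 113, 2008.

\bibitem{DLR79} D. Dobkin, R. Lipton and S. Reiss. Linear programming is log-space hard for P. {\em Inform. Process. Lett.} 8, 1979.

\bibitem{FSP16} H. Fawzi, J. Saunderson and P. Parrilo. Sparse sums of squares on finite abelian groups and improved semidefinite lifts. {\em Math. Program.} 160, 2016.

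\bibitem{Gao15} J. Gao. Quantum union bounds for sequential projective measurements. {\em Phys. Rev. A} 92, 2015.

\bibitem{GKR15} S. Goldwasser, Y. Kalai and G. Rothblum. Delegating computation: interactive proofs for muggles. {\em J. ACM} 62, 2015.

\bibitem{GLS88} M. Gr\"otschel, L. Lov\'asz and A. Schrijver. {\em Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{Las01} J. B. Lasserre. Global optimization with polynomials and the problem of moments. {\em SIAM J. Optim.} 11, 2001.

\bibitem{LS19} Y. T. Lee and A. Sidford. Solving linear programs with sqrt(rank) linear system solves. arXiv:1910.08033, 2019.

\bibitem{LST26} C.-H. Liu, A. Sidford and T.-W. Tu. Near-optimal parallel $M$-matrix scaling. arXiv:2610.22302, 2026.

\bibitem{LFKN92} C. Lund, L. Fortnow, H. Karloff and N. Nisan. Algebraic methods for interactive proof systems. {\em J. ACM} 39, 1992.

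\bibitem{Nem94} A. Nemirovski. On parallel complexity of nonsmooth convex optimization. {\em J. Complexity} 10, 1994.

\bibitem{NN94} Yu. Nesterov and A. Nemirovskii. {\em Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.

\bibitem{NT02} Yu. Nesterov and M. Todd. On the Riemannian geometry defined by self-concordant barriers and interior-point methods. {\em Found. Comput. Math.} 2, 2002.

\bibitem{PV76} M. Paterson and L. Valiant. Circuit size is nonlinear in depth. {\em Theoret. Comput. Sci.} 2, 1976.

\bibitem{PF79} N. Pippenger and M. Fischer. Relations among complexity measures. {\em J. ACM} 26, 1979.

\bibitem{Ren88} J. Renegar. A polynomial-time algorithm, based on Newton's method, for linear programming. {\em Math. Program.} 40, 1988.

\bibitem{Ren14} J. Renegar. Efficient first-order methods for linear programming and semidefinite programming. arXiv preprint, September 2014.

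\bibitem{RSW96} R. Rivest, A. Shamir and D. Wagner. Time-lock puzzles and timed-release crypto. Technical report, MIT, 1996.

\bibitem{SZ26} Z. Song and R. Zhang. A matrix Lee--Sidford barrier and faster semidefinite programming. arXiv:2611.30757, 2026.

\bibitem{TS17} A. Ta-Shma. Explicit, almost optimal, epsilon-balanced codes. {\em STOC}, 2017.

\bibitem{TY96} M. Todd and Y. Ye. A lower bound on the number of iterations of long-step primal-dual linear programming algorithms. {\em Ann. Oper. Res.} 62, 1996.

\bibitem{Vla25} A. Vladu. Breaking the barrier of self-concordant barriers: faster interior point methods for M-matrices. {\em STOC}, 2025.

\end{thebibliography}

\end{document}
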